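# Drilling long geodesics from hyperbolic 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how fast the volume of the complement of a simple closed geodesic can grow with its length in a fixed closed hyperbolic 3-manifold. The growth exponent is $3/2$, both in the worst case and for almost every geodesic. In particular, the linear bound conjectured by Bridgeman fails in every such manifold.

## 1. Introduction

Removing a simple closed geodesic $\gamma$ from a closed orientable hyperbolic 3-manifold $M$ leaves a manifold which is again hyperbolic [Ko, Sa], and of larger volume [Th]. Bridgeman [Br] conjectured that the volume goes up by at most $\pi\ell(\gamma)$. Agol [Ag] found examples where the constant $\pi$ is exceeded, which left the question of whether some linear bound holds; see [Vi] for a recent account. The estimates of [Ag, AST, Vi] are linear when $\gamma$ has an embedded tube of definite radius, but a long geodesic in a fixed manifold has no such tube. Here we study drilling along long geodesics.

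Let $V_M(L)$ be the largest value of $\operatorname{vol}(M\setminus\gamma)$ over simple closed geodesics of length at most $L$. Our main result gives its growth exponent.

**Theorem 1.1.** *There is an absolute constant $c>0$ with the following property. For every closed orientable hyperbolic 3-manifold $M$ and every $\varepsilon>0$ there is $C_{M,\varepsilon}$ such that, for all large $L$,*
$$c\,\frac{L^{3/2}}{\sqrt{\operatorname{vol}(M)}}\;\le\; V_M(L)\;\le\; C_{M,\varepsilon}\,L^{3/2+\varepsilon}.$$

So no linear bound holds, even with a constant depending on $M$. We know of no earlier superlinear lower bound in a fixed manifold, and of no subquadratic upper bound valid for all $\gamma$. By contrast, for lifts of geodesics to the unit tangent bundle of a surface the volume is at most linear [BePS].

Luo and Marković [LM] recently proved that most long closed geodesics in $M$ are simple. It turns out that most are also nearly extremal.

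**Theorem 1.2.** *As $L\to\infty$, a proportion tending to $1$ of the closed geodesics $\gamma\subset M$ of length at most $L$ are simple and satisfy*
$$c\,\frac{\ell(\gamma)^{3/2}}{\sqrt{\operatorname{vol}(M)}}\;\le\;\operatorname{vol}(M\setminus\gamma)\;\le\;C_{M,\varepsilon}\,\ell(\gamma)^{3/2+\varepsilon}.$$

The upper bound only uses that $\gamma$ is made of straight pieces. It therefore also improves the quadratic bound for polygonal links that comes from counting crossings.

**Corollary 1.3.** *A hyperbolic link in $S^3$ that can be built from $n$ sticks has volume at most $C_\varepsilon n^{3/2+\varepsilon}$.*

The lower bound starts from a construction of Basmajian, Parlier and Souto [BPS]. They string prescribed segments together and straighten the result. At a cost of about $\log(1/\varepsilon)$ in length per segment, the resulting geodesic follows every segment to within $\varepsilon$. Their segments are chosen to fill a surface. Ours are chosen at random, so that in many tiny balls they weave like the lines of a cubical lattice. With rotation invariant connections, the straightened path is itself a uniformly random geodesic (Theorem 3.3). The other ingredient is that each woven ball contributes a definite amount of volume, whatever the geodesic does elsewhere (Theorem 2.5).

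The upper bound uses Guth's polynomial partitioning [Gu], applied recursively as in the work of Aronov and Sharir on depth cycles of lines [AS]. We do not know whether the $\varepsilon$ in the exponent can be removed.

## 2. Geodesics in branched covers

Let $\Lambda$ be a locally finite union of disjoint geodesics in $\mathbb R^3$ or in $M$. Consider the orbifold whose charts along $\Lambda$ are double branched covers, with the pulled back metric. It is non-positively curved, so its universal cover is a CAT(0) 3-manifold [BH, III.G.2.15], which we call the *branched cover*. Its metric has cone angle $4\pi$ along the lifts of $\Lambda$ and is smooth elsewhere.

Our model is the family of disjoint lines
$$E=\bigcup_{i\in\mathbb Z/3}\{x\in\mathbb R^3:\ x_{i+1}\in\mathbb Z,\ x_{i+2}\in\mathbb Z+\tfrac12\}.$$
Its branched cover is denoted by $X_E$.

**Lemma 2.1.** *The space $X_E$ is Gromov hyperbolic.*

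*Proof.* It is proper and cocompact, so it suffices to show that it contains no flat plane $F$ [BH, III.H.1.5].

Suppose $F$ contains a singular point. The link of this point is the spherical suspension of a circle of length $4\pi$, and $F$ gives a closed geodesic of length $2\pi$ in it. A great circle missing the poles does not close up in this link, so the geodesic passes through both poles. Hence $F$ contains the whole singular line.

Thus the singular lines meeting $F$ cut it into strips and half-planes. These project isometrically to $\mathbb R^3$, with interiors disjoint from $E$. If there are no such lines, we get a plane disjoint from $E$, which is absurd.

Otherwise, say one of the pieces is bounded by a line parallel to the first axis. Its image in the $(x_2,x_3)$-plane starts at a point of $\mathbb Z\times(\mathbb Z+\frac12)$, and is either a ray or a segment ending at another such point. It therefore crosses $\{x_3\in\mathbb Z\}$ or $\{x_2\in\mathbb Z+\frac12\}$. So the interior of the piece meets $E$, a contradiction. $\square$

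Set $\theta=10^{-2}$ and $\eta=10^{-4}$. Suppose $a,b\in X_E$ lie within $(1+\eta)R$ of a point $o$, and $d(a,b)\ge0.009R$. By hyperbolicity, $[a,b]$ passes within $0.996R+O(1)$ of $o$. Paths that avoid a ball centered on a geodesic are exponentially long in its radius [BH, III.H.1.6]. We can therefore fix $R$ so large that, for all such $a,b,o$,

$$\text{every path from $a$ to $b$ outside $B(o,(1-\eta)R)$ is longer than $4R$.}\tag{1}$$

Let $\gamma\subset M$ be a simple closed geodesic with branched cover $X$, and let $B\subset\mathbb R^3$ be the ball of radius $10R$ about the origin. A *cage of scale $s$* is a smooth embedding $\varphi:B\to M$ such that $\varphi^{-1}(\gamma)=E\cap B$ and $d\varphi$ multiplies lengths by factors between $s/(1+\eta)$ and $s(1+\eta)$. Its *center* is $\varphi(0)$.

The next lemma says that $X$ looks negatively curved from the center of a cage.

**Lemma 2.2.** *Let $y\in X$ be a lift of the center of a cage of scale $s$, and let $r=Rs$. Then for all $a,b\ne y$,*
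$$\angle_y(a,b)>\theta\quad\Longrightarrow\quad d(y,[a,b])\le r.\tag{2}$$
*Moreover, at most $n_0$ lifts of the center lie within $2r$ of $y$, where $n_0$ is an absolute constant.*

*Proof.* Rescale so that $s=1$. The orbifold universal cover of $B$ has two path metrics, one from $\mathbb R^3$ and one from $M$. With these it maps by local isometries to $X_E$ and to $X$ respectively.

In either metric, two points within $3R$ of a given lift of the origin are joined by a shortest path that avoids the boundary. Local geodesics in CAT(0) spaces are geodesics, so both maps send the ball of radius $3R$ isometrically onto a ball. Thus the closed ball of radius $2R$ about $y$ embeds in $X_E$ with distortion at most $1+\eta$. This gives $n_0$.

Now suppose that $d(y,[a,b])>R$, and project $[a,b]$ radially to the sphere of radius $R$ about $y$. If $[a,b]$ is subdivided, Alexandrov's lemma [BH, I.2.16] shows that the comparison angles of the pieces at $y$ add up to at most $\pi$. So the projected path has length at most $\pi R$. If $\angle_y(a,b)>\theta$, its endpoints are at least $2R\sin(\theta/2)$ apart. Its image in $X_E$ then contradicts (1). $\square$

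For the next two lemmas, $W$ is a closed oriented manifold with universal cover $X$. We are given a $\pi_1W$-invariant set $Y\subset X$ of smooth points which satisfy (2) and are pairwise more than $2r$ apart.

Let $x,y\in Y$ be distinct and let $b\neq x,y$. By (2),
$$\angle_y(x,b)>\theta\quad\Longrightarrow\quad d(x,b)\ge d(x,y)+d(y,b)-2r>d(y,b).\tag{3}$$
In particular,
$$\min\{\angle_y(x,b),\angle_x(y,b)\}\le\theta.\tag{4}$$

We first adjust directions slightly, so that a point hidden behind $y$ is seen in exactly the direction of $y$. This idea is due to Bestvina, Bromberg, Fujiwara and Sisto [BBFS]. In our setting it has a short proof.

**Lemma 2.3.** *There is an equivariant family of maps $u_x$, for $x\in Y$, from $X\setminus\{x\}$ to the unit sphere of $T_xX$, such that:*

1. *$u_x(v)$ is within angle $2\theta$ of the direction from $x$ to $v$;*
2. *$u_x(v)=u_x(y)$ whenever $y\in Y\setminus\{x\}$ and $\angle_y(x,v)>4\theta$.*

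*Proof.* Fix $x$, and set $\angle_v\equiv0$ for $v\notin Y$. Call $a,b\ne x$ *linked* if $\angle_a(x,b)>4\theta$ or $\angle_b(x,a)>4\theta$. A *chain* is a finite sequence of distinct points in which consecutive terms are linked.

We claim that if $w\in Y$ is not in a given chain, and $\angle_v(x,w)\le\theta$ for all its terms $v$, then any two terms subtend an angle at most $2\theta$ at $w$.

We argue by induction on the number of terms, the case of one term being trivial. Among the terms in $Y$, let $y$ be one closest to $x$. By (3), every other term $v$ satisfies $\angle_v(x,y)\le\theta$. So the neighbors $v$ of $y$ in the chain satisfy $\angle_y(x,v)>4\theta$.

The inductive hypothesis applies, with $y$ in place of $w$, to the subchains on either side of $y$. Hence $\angle_y(x,v)>2\theta$ for every term $v\ne y$. It follows that $\angle_y(w,v)>\theta$, and so $\angle_w(y,v)\le\theta$ by (4). This proves the claim.

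Taking $w=x$, we see that each class of the equivalence relation generated by linking has angular diameter at most $2\theta$ at $x$. Let $u_x(v)$ be the direction of a chosen representative of the class of $v$. Do this for one $x$ in each orbit, and extend equivariantly. $\square$

We now turn these directions into a bounded cocycle. Related uses of projections appear in [FPS], and an analytic way of extracting simplicial volume from local negative curvature appears in [CW]. We write $\|W\|$ for the simplicial volume.

**Lemma 2.4.** *We have $\|W\|\ge\frac1{12}\,|Y/\pi_1W|$.*

*Proof.* For $y\in Y$ choose, equivariantly, a non-negative 3-form $\omega_y$ on $T_yX$ with integral $1$, supported in the ball of radius $1/4$. For $a_0,\dots,a_3\notin Y$, let $c_y(a_0,\dots,a_3)$ be the integral of $\omega_y$ over the affine simplex with vertices $u_y(a_i)$.

This is a cocycle, and $|c_y|\le1$. It vanishes if two of the $u_y(a_i)$ agree. It also vanishes if all the angles $\angle_y(a_i,a_j)$ are less than $1$, since the simplex then misses the support of $\omega_y$.

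Given $a,b,e\notin Y$, call $y$ *exceptional* if $\angle_y(a,b)\ge1$ and $u_y(e)\notin\{u_y(a),u_y(b)\}$. We claim that at most two points are exceptional.

Let $y\ne y'$ be exceptional. After exchanging $a$ and $b$ if necessary, $\angle_y(y',a)\ge1/2$. By (4) we get in turn
$$\angle_{y'}(y,a)\le\theta,\qquad \angle_{y'}(y,b)\ge1-\theta,\qquad \angle_y(y',b)\le\theta .$$
Lemma 2.3 gives $u_{y'}(a)=u_{y'}(y)$ and $u_y(b)=u_y(y')$.

If $\angle_y(y',e)>4\theta$, then $u_{y'}(e)=u_{y'}(y)=u_{y'}(a)$, which is excluded. Hence $\angle_y(e,b)\le5\theta$. In the same way $\angle_{y'}(e,a)\le5\theta$. So of any two exceptional points, one sees $e$ close to $a$ and the other sees $e$ close to $b$. No exceptional point does both, and the claim follows.

A simplex has six pairs of vertices, so $c=\sum_yc_y$ has at most $12$ non-zero terms on each quadruple. To allow vertices in $Y$, first move the points of $Y$ equivariantly off $Y$. Then $c$ defines a singular cocycle on $W$ of norm at most $12$.

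We evaluate $c$ on a fine triangulation. Given $y$, take a small ball around it which is a union of much smaller simplices. Simplices outside this ball subtend small angles at $y$, so $c_y$ vanishes on them. On the boundary of the ball, the piecewise affine extension of $u_y$ is close to the radial projection. It thus has degree one around the support of $\omega_y$.

So $c_y$ sums to $1$ over the simplices of $X$. Therefore $\langle c,[W]\rangle=|Y/\pi_1W|$, and the lemma follows. $\square$

This brings us to the main tool for the lower bound. Below, $v_3$ is the volume of the regular ideal tetrahedron.

**Theorem 2.5.** *There is an absolute constant $c_0>0$ such that, if $\gamma$ has $Q$ disjoint cages of the same scale, then $\operatorname{vol}(M\setminus\gamma)\ge c_0Q$.*

*Proof.* The orbifold defined by $\gamma$ is finitely covered by a manifold [BLP, Corollary 1.3]. The fundamental group of this manifold is residually finite, by [He] and geometrization. So there is a manifold cover $W$, of some degree $d$, in which no essential loop of length at most $2r$ is based above a center.

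There are $dQ$ points of $W$ above the centers. By Lemma 2.2, at most $n_0$ of them lie within $2r$ of any given one. We can thus select at least $dQ/n_0$ of them which are pairwise more than $2r$ apart. Lemma 2.4, applied to their lifts, gives $\|W\|\ge dQ/(12n_0)$.

On the other hand, $W$ is a Dehn filling of a $d$-fold cover of $M\setminus\gamma$. Hence $v_3\|W\|\le d\operatorname{vol}(M\setminus\gamma)$ by [Th, §6.5]. $\square$

## 3. Geodesics in $\mathbb H^3$ and on manifolds

The following is the three-dimensional form of [BPS, Lemma 2.3].

**Lemma 3.1.** *Let $a,p,q,b\in\mathbb H^3$ satisfy $\angle_p(a,q)\ge\theta_0$ and $\angle_q(p,b)\ge\theta_0$, where $0<\theta_0\le1$. Let $x\in[p,q]$ be at distance at least $t>\log(2/\theta_0)$ from both $p$ and $q$. Then $\tanh d(x,[a,b])\le4e^{-t}/\theta_0$.*

*Proof.* Use cylindrical coordinates $(\rho,\phi,z)$ about the line through $p$ and $q$, with $z$ increasing from $p$ to $q$. The formula for the angle of parallelism gives
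$$z(a)\le z(p)+\log(2/\theta_0),\qquad z(b)\ge z(q)-\log(2/\theta_0).$$
In the hyperboloid model one sees that, along $[a,b]$, the quantity $e^{i\phi}\tanh\rho$ is a linear combination of $e^z$ and $e^{-z}$. Its modulus is less than $1$ at both ends. So it is at most $e^{z(a)-z}+e^{z-z(b)}$ in between. Now take $z=z(x)$. $\square$

The same argument allows $a=p$.

For the rest of the section, $L$ is large and
$$s=\sqrt{\operatorname{vol}(M)/L},\qquad Q_L=\operatorname{vol}(M)/s^3=L^{3/2}/\sqrt{\operatorname{vol}(M)}.$$
The constants $c_1,c_2$ are absolute, while $c'$ and implied constants may depend on $M$.

Choose a maximal family of points $y_j\in M$ whose balls of radius $40Rs$ are disjoint. Their number is comparable to $Q_L$, with absolute constants. Let $B_j$ be the ball of radius $20Rs$ about $y_j$. Using exponential coordinates rescaled by $1/s$, identify it with the Euclidean ball of radius $20R$. A geodesic arc of length $t$ meets $O(t/s+1)$ of these balls.

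Let $E_1,\dots,E_k$ be the lines of $E$ that come within $11R$ of the origin. A *passage* of a geodesic arc through $B_j$ is a maximal subarc contained in $B_j$. We call a family of arcs *$\tau$-woven at $y_j$* if:

- exactly $k$ of its passages come within $(20R-\tau)s$ of $y_j$;
- these passages are chords whose endpoints, in the rescaled coordinates, are within $\tau$ of those of the chords $E_1,\dots,E_k$.

Fix an absolute $\tau>0$ so small that, for small $s$, a simple closed geodesic which is $3\tau$-woven at $y_j$ has a cage inside $B_j$. The cage is a $C^1$-small perturbation of the coordinate map.

A *random segment* of given length is one whose initial vector is distributed according to the Liouville probability measure.

**Lemma 3.2.** *Take $N$ independent random segments of length $t$, where $1\le t\le(\log L)^3$ and $L/2\le Nt\le L$. With probability at least $1-e^{-\sqrt L}$, they are $\tau$-woven at $c_1Q_L$ or more of the points $y_j$.*

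*Proof.* Fix $j$ and a non-empty open set of chords of the Euclidean ball. The expected number of complete passages of one segment along these chords is asymptotic to $ts^2/\operatorname{vol}(M)=t/L$, times a positive constant depending only on the set. The probability that the segment has an endpoint in $B_j$ is $O(s^3)=o(t/L)$.

Repeated passages are also negligible. The lines of $\mathbb H^3$ meeting two lifts of $B_j$ at distance $u$ have measure $O(s^4e^{-2u})$. There are $O(e^{2u})$ lifts within distance $u$ of a given one. So the expected number of pairs of passages is $O(t^2s^4)=o(t/L)$.

There are therefore absolute constants $\alpha,\beta>0$ with two properties. A segment meets $B_j$ with probability at most $\beta/N$. For each $i$, with probability at least $\alpha/N$ it has exactly one passage and this passage is $\tau$-close to $E_i$. The family is thus $\tau$-woven at $y_j$ with probability at least
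$$N(N-1)\cdots(N-k+1)\,(\alpha/N)^k\,(1-\beta/N)^N\ \ge\ \tfrac12\alpha^ke^{-\beta}.$$

The expected number of woven points is then at least $2c_1Q_L$, for an absolute $c_1>0$. Changing one segment changes this number by $O(t/s)$. By McDiarmid's bounded differences inequality [Mc], it falls below $c_1Q_L$ with probability at most
$$\exp\left(-c'\frac{Q_L^2s^2}{Nt^2}\right)\le e^{-\sqrt L}.\qquad\square$$

We now string the segments together.

**Theorem 3.3.** *All but $\exp(2L-c'(\log L)^2)$ of the closed geodesics with length in $(L-1,L]$ are $3\tau$-woven at $c_2Q_L$ or more of the points $y_j$.*

*Proof.* Set $G=(\log L)^2$, $T=(\log L)^3$ and $N=\lfloor L/(T+10G)\rfloor$. We build a random broken path in $\mathbb H^3$.

Choose $p_0$ uniformly in a fundamental domain for $M$. Given $p_{i-1}$, travel a distance $T$ in a uniformly random direction to a point $q_i$. Then choose $p_i$ according to the heat kernel at time $G$ centered at $q_i$. Stop at $p_N$, and let $v$ be the unit vector at $p_0$ pointing to $p_N$.

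Every step is rotation invariant, so the projection of $v$ to $M$ has exactly the Liouville distribution.

By the spectral gap of $M$, the projection of $p_i$ has conditional density $1+O(e^{-c'G})$ with respect to normalized volume. So the joint law of the projected segments $[p_{i-1},q_i]$ has density at most $2$ with respect to that of independent random segments. Define the *core* of $[p_{i-1},q_i]$ by removing length $20G$ from each end. By Lemma 3.2, the cores are $\tau$-woven at $c_1Q_L$ points, except with probability $2e^{-\sqrt L}$.

Next, except with probability $e^{-c'G}$, we have
$$d(q_i,p_i)\le10G,\qquad \angle_{p_{i-1}}(p_0,q_i)\ge e^{-G},\qquad \angle_{q_i}(p_{i-1},p_N)\ge e^{-G}$$
for all $i$, the second condition being omitted for $i=1$. The first holds because the radial law of the heat kernel has density proportional to $\rho\sinh\rho\;e^{-\rho^2/4G}$. The other two hold because the directions from $p_{i-1}$ to $q_i$ and from $q_i$ to $p_N$ are uniform given the preceding steps.

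Assume all of these events occur. By Lemma 3.1, each core is followed to within $e^{-G}$ by a subarc of $[p_0,p_N]$.

Put $D_i=d(p_0,p_i)$. By the law of cosines, the point of $[p_{i-1},q_i]$ at distance $t$ from $p_{i-1}$ has distance from $p_0$ between $D_{i-1}+t-3G$ and $D_{i-1}+t$. Hence
$$T-13G\le D_i-D_{i-1}\le T+10G.$$
The subarc following the $i$-th core therefore lies between distances $D_{i-1}$ and $D_i$ from $p_0$. In particular these subarcs are disjoint, and $D_N\le L$.

Let $\sigma_v$ be the segment of length $L$ with initial vector $v$. Apart from the $N$ subarcs, it consists of $N+1$ arcs of total length $O(NG)=O(L/\log L)$. These meet only $O(L/(s\log L)+N)=o(Q_L)$ of the balls $B_j$. At each remaining point where the cores are $\tau$-woven, $\sigma_v$ is $2\tau$-woven.

Call $v$ *bad* if $\sigma_v$ is $2\tau$-woven at fewer than $c_2Q_L$ points, where $c_2=c_1/2$. We have shown that the bad vectors have Liouville measure at most $e^{-c'G}$.

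Finally, let $\gamma$ be a closed geodesic with length in $(L-1,L]$. Let $U_\gamma$ be the set of $v$ such that $\sigma_v$ stays within $L^{-2}$ of a fixed arc of length $L$ running along $\gamma$. By convexity it suffices to control the endpoints of a lift, so $U_\gamma$ has measure at least $c'L^{-10}e^{-2L}$.

Each $v$ lies in boundedly many sets $U_\gamma$. Indeed, a deck transformation representing $\gamma$ moves the start of a lift of $\sigma_v$ to within distance $2$ of its end.

If $\gamma$ is $3\tau$-woven at fewer than $c_2Q_L$ points, then all of $U_\gamma$ is bad, since $L^{-2}=o(s)$. So there are $O(L^{10}e^{2L-c'G})$ such geodesics. $\square$

## 4. Polygonal links

In this section $M\subset\mathbb R^q$ is a fixed simplicial complex which is a closed oriented 3-manifold. A link $\Lambda\subset M$ is *polygonal* if it misses the edges of $M$ and is a union of segments, each lying in a tetrahedron and meeting its boundary at most in endpoints. We assume that $M\setminus\Lambda$ is hyperbolic.

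We begin with a version of Gromov's method of bounding simplicial volume by counting the deepest strata of a stratification [Gr, AK].

**Lemma 4.1.** *Let $Z_0\subset Z_1\subset Z_2\subset Z_3=M$ be subcomplexes of some triangulation, with $\dim Z_i\le i$ and with $\Lambda$ a subcomplex of $Z_1$. Suppose each component of each $Z_i\setminus Z_{i-1}$ either lies in $\Lambda$, or misses $\Lambda$ and has trivial image in $\pi_1(M\setminus\Lambda)$. Then $\operatorname{vol}(M\setminus\Lambda)\le v_3F$, where $F$ is the number of flags of simplices $\sigma_0\subset\sigma_1\subset\sigma_2\subset\sigma_3$ with $\dim\sigma_i=i$ and $\sigma_i\subset Z_i$.*

*Proof.* Take the barycentric subdivision and lift it to the universal cover of $M\setminus\Lambda$, completed by the lifts of $\Lambda$. Map the vertices equivariantly to $\mathbb H^3\cup\partial\mathbb H^3$ as follows. Those on a lift of $\Lambda$ go to the corresponding parabolic point. Those in a lift of any other component go to a single point of $\mathbb H^3$. This is possible because such a lift has trivial stabilizer.

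Straightening the simplices gives a map of degree one, so their signed volumes add up to $\operatorname{vol}(M\setminus\Lambda)$ [Th, Chapter 6]. If two vertices of a simplex lie in the same $Z_i\setminus Z_{i-1}$, so does the edge between them. They then have the same image, and the straight simplex is degenerate. The remaining simplices correspond to the flags in the statement. $\square$

A semialgebraic set in $\mathbb R^q$ has *complexity at most $b$* if it is defined by at most $b$ polynomials of degree at most $b$. Closures, connected components and Boolean combinations of boundedly many such sets have complexity $b^{O(1)}$. A compact such set has a triangulation, compatible with given subsets of complexity $b$, with $b^{O(1)}$ simplices of complexity $b^{O(1)}$. See [BPR, Chapters 5 and 11].

**Lemma 4.2.** *Suppose $M$ is covered by finitely many compact sets $K$, called blocks, such that $K$ and $K\cap\Lambda$ have complexity at most $b\ge2$. Suppose each point lies in at most four blocks, and at most $J$ sets of blocks have a common point. Then $\operatorname{vol}(M\setminus\Lambda)\le Jb^{O(1)}$.*

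*Proof.* Triangulate each pair $(K,K\cap\Lambda)$ separately, and call the open simplices *cells*. Each cell is contractible, and either lies in $\Lambda$ or misses it. Define the following compact sets.

- $Z_2$ is the union of the cells of dimension at most $2$.
- $Z_1$ is the union of the cells of dimension at most $1$ and of the frontiers of $t\cap t'$ in $t'$, for all 2-cells $t,t'$. Divide each of these sets into $b^{O(1)}$ points and open arcs.
- $Z_0$ consists of these points, the endpoints of the arcs, and the frontiers of $a\cap a'$ in $a'$, for all arcs $a,a'$.

A 3-cell is open and closed in $M\setminus Z_2$. The part of a 2-cell outside $Z_1$ is open and closed in $Z_2\setminus Z_1$. The part of an arc outside $Z_0$ is open and closed in $Z_1\setminus Z_0$. So every component of every $Z_i\setminus Z_{i-1}$ lies in a cell. Lemma 4.1 therefore applies to any semialgebraic triangulation compatible with these sets and $\Lambda$.

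Each point of $Z_0$ is produced by a set of blocks with a common point, and each such set produces $b^{O(1)}$ points. Near a point of $Z_0$, only four blocks are involved. So $Z_1$ has $b^{O(1)}$ branches there, and $Z_2$ has $b^{O(1)}$ sheets along each branch. Thus $F\le Jb^{O(1)}$. $\square$

To find the blocks we use Guth's theorem [Gu]. There is a constant $C_0$ such that, for any $m$ lines in $\mathbb R^3$ and any $D\ge1$, some non-zero polynomial $P$ of degree at most $D$ has the following property. The set $\{P\ne0\}$ has at most $C_0D^3$ components, and each meets at most $C_0m/D^2$ of the lines.

**Theorem 4.3.** *If $\Lambda$ is polygonal with $n$ segments, then $\operatorname{vol}(M\setminus\Lambda)\le C_{M,\varepsilon}\,n^{3/2+\varepsilon}$.*

*Proof.* Fix a large $D$. Implied constants may depend on $D$ and $M$.

Move the vertices of $\Lambda$ slightly inside the open simplices containing them. We can arrange that no surface of degree at most $D$ contains more than $O(1)$ of the segments in a tetrahedron. This is a dimension count. Among any set of segments, a third are pairwise disjoint and so vary independently. The lines on a surface form a set of positive codimension in the space of lines, and the surfaces depend on $O(1)$ parameters.

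We build a tree whose root is $M$. Put $m_i=n(C_0/D^2)^i$, and let $j=O(\log n)$ be the first index with $m_j<1$. Each node $v$ at level $i$ carries an open set $O_v$ which meets at most $m_i$ segments.

At level $0$ are the children of the root, and their sets are the open tetrahedra. If $v$ has level $i<j$, apply Guth's theorem to the lines of the segments meeting $O_v$, obtaining a polynomial $P_v$. The children of $v$ carry the intersections of $O_v$ with the components of $\{P_v\ne0\}$.

For $v$ at level $i$, let $\mathcal F_v$ consist of the barycentric coordinates of its tetrahedron and the polynomials of its strict ancestors. For a small $\delta>0$, to be chosen below, set
$$K_v=\{p\in O_v:\ |P(p)|\ge(i+1)\delta\ \text{ for all }P\in\mathcal F_v\}.$$
Define $K_v^\circ$ in the same way with strict inequalities, and let $K_v=M$ at the root. Let $U_v$ be $K_v$ with the sets $K_w^\circ$ of its children removed.

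The sets $U_v$ are compact, have complexity $O(\log n)$, and cover $M$. Since $K_w\subset K_v^\circ$ when $w$ is a child of a node $v$ other than the root, two of them meet only if one node is the parent of the other.

Let $v$ have level $i<j$. Each point of $U_v$ satisfies $|P|\le(i+2)\delta$ for some $P\in\mathcal F_v\cup\{P_v\}$. Among the segments meeting $O_v$, only $O(1)$ lie in $\{P_v=0\}$. None lies in the zero set of a member of $\mathcal F_v$.

On the other segments, mark the zeros of these polynomials. There are $O(m_i\log n)$ marked points. As $\delta\to0$, the intersections of those segments with $U_v$ shrink to marked points. At the root, mark the points where $\Lambda$ crosses a face. At level $j$ there are no segments.

Choose a linear function $h$ on $\mathbb R^q$ that separates all the marked points, and then choose $\delta$ small. For each $v$, cut $\mathbb R$ into closed intervals $I$ midway between the heights of its marked points. The sets $U_v\cap h^{-1}(I)$ are our blocks. Each meets $O(1)$ segments, so we may take $b=O(\log n)$ in Lemma 4.2. Each point lies in at most four blocks.

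All the sets $U_v$ are sliced by the same function $h$. Hence the number of intersecting sets of blocks coming from a node and its parent is at most a constant times their total number of intervals. There are $O((C_0D^3)^i)$ nodes at level $i$, so
$$J=O\Big(\log n\sum_{i=0}^{j}(C_0D^3)^i(m_i+1)\Big)=O\big((\log n)^2\,n^{\kappa}\big),\qquad \kappa=\frac{\log(C_0D^3)}{\log(D^2/C_0)}.$$
Since $\kappa\to3/2$ as $D\to\infty$, the theorem follows from Lemma 4.2. $\square$

## 5. Quantitative drilling

It remains to put the two bounds together. We use two counting results. The number of oriented primitive closed geodesics of length at most $L$ in $M$ is asymptotic to $e^{2L}/2L$ [Ma]. The proportion of them that are simple tends to $1$ [LM].

*Proof of Theorems 1.1 and 1.2.* For the upper bound, fix a triangulation of $M$ by geodesic tetrahedra. Barycentric coordinates in the hyperboloid model identify $M$ with a Euclidean simplicial complex, and geodesic arcs in a tetrahedron with straight segments.

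Let $\gamma$ be a simple closed geodesic. Perturbing the vertices of the triangulation does not change this complex, and makes $\gamma$ polygonal. A geodesic arc of length $1$ crosses boundedly many tetrahedra, so $\gamma$ has $O(\ell(\gamma))$ segments. Theorem 4.3 gives the upper bound in both theorems.

For the lower bound, Theorems 3.3 and 2.5 show that all but $\exp(2L-c'(\log L)^2)$ of the simple closed geodesics with length in $(L-1,L]$ satisfy
$$\operatorname{vol}(M\setminus\gamma)\ge c_0c_2\,\frac{L^{3/2}}{\sqrt{\operatorname{vol}(M)}}.$$
The number of simple closed geodesics with length in this interval is comparable to $e^{2L}/L$, which is much larger than the number of exceptions. This proves Theorem 1.1.

Summing the exceptions over consecutive unit intervals between $L/2$ and $L$ proves Theorem 1.2, because the geodesics shorter than $L/2$ form a negligible proportion. $\square$

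Finally we return to links made of sticks.

*Proof of Corollary 1.3.* View $S^3$ as the boundary of a 4-simplex, and place a rescaled copy of the polygon inside one of its tetrahedra. Then apply Theorem 4.3. $\square$
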